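\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tM}{\widetilde M}
\newcommand{\tbm}{\overline{tb}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1:}}

\begin{document}

\title[Legendrian L-space knots]{Legendrian L-space knots:\\ maximal Thurston--Bennequin number and contact width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every L-space knot of genus $g$ has a Legendrian representative with Thurston--Bennequin number $2g-1$, as conjectured by Lidman and Sivek. It follows that its contact width is $2g-1$, that its Legendrian mountain range has the outline of that of a positive torus knot, and that each of its non-L-space surgeries is Stein fillable. The main step is to construct, for every fibered knot, a taut foliation of the exterior with boundary slope $2g-1$.
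\end{abstract}

\maketitle

\section{Introduction}

In this paper we study Legendrian representatives of L-space knots in the tight contact $S^3$. Our aim is to find the top of the Legendrian mountain range of such a knot, and to find how thick a solid torus representing it can be. We will show that both answers are the same as for positive torus knots.

We first fix terminology. The curve $p\mu+q\lambda$ on the boundary of a knot exterior has slope $p/q$; this is the reciprocal of the convention in \cite{EH1,La}. The \emph{contact width} $w(K)$ of Etnyre and Honda \cite{EH1} is the supremum of the dividing slopes of solid tori with convex boundary representing $K$. It is at least the maximal Thurston--Bennequin number $\tbm(K)$, and equality is the first condition in their uniform thickness property. The Bennequin inequality gives $\tbm(K)\le 2g-1$, where $g$ is the genus. A nontrivial knot is an \emph{L-space knot} if some positive surgery on it is a Heegaard Floer L-space. Its L-space surgeries are then those of slope at least $2g-1$.

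Etnyre and Honda classified Legendrian torus knots \cite{EH2}. LaFountain \cite{La} treated the iterated cablings of positive torus knots in which each cabling slope exceeds the width of the preceding knot. He showed that they satisfy $w=\tbm=2g-1$ and are Legendrian simple. By work of Hedden and Hom \cite{He1,Hom}, these are exactly the iterated torus knots that are L-space knots. Lidman and Sivek \cite{LSi} conjectured that $\tbm=2g-1$ for every L-space knot, and verified this for Berge knots. It also holds for closures of positive braids.

L-space knots are fibered \cite{Ni} and strongly quasipositive \cite{He2}, so they have transverse representatives with self-linking number $2g-1$. This is not enough: the cable of the positive trefoil of slope $1/2$ has both properties, but has $g=2$ and $\tbm=2$ \cite{ELT}. Our main result settles the conjecture.

\begin{theorem}\label{main}
If $K$ is an L-space knot of genus $g$, then $\tbm(K)=2g-1$.
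\end{theorem}

Thus LaFountain's computation of the width and of the classical invariants holds for all L-space knots.

\begin{corollary}\label{width}
If $K$ is an L-space knot of genus $g$, then $w(K)=2g-1$. A pair of integers $(r,tb)$ is realized by a Legendrian representative of $K$ if and only if $tb+r$ is odd and $tb+|r|\le 2g-1$.
\end{corollary}

\begin{corollary}\label{surgery}
Every surgery of slope less than $2g-1$ on an L-space knot of genus $g$ carries a Stein fillable contact structure.
\end{corollary}

We do not decide whether all L-space knots are Legendrian simple.

The Legendrian knot in Theorem \ref{main} comes from a foliation of its exterior, which exists for every fibered knot.

\begin{theorem}\label{foliation}
Let $K\subset S^3$ be a fibered knot of genus $g\ge1$. Its exterior has a cooriented taut foliation, transverse to the boundary. The boundary foliation has no Reeb annuli and has closed leaves of slope $2g-1$, and its holonomy along this slope moves some leaves up and others down.
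\end{theorem}

Roberts \cite{Ro} realized slopes near $0$ for fibered knots, and Nie \cite{Nie} constructed taut foliations on all surgeries of slope less than $2g-1$ on positive braid knots. Our leaves are normal surfaces, indexed by the points of a line on which the knot group acts. Li \cite{Li} passed from such actions to foliations in Heegaard genus two by a different method. We minimize weight minus $a$ times Euler characteristic, and raise $a$ in small steps, using each family of minimizers as barriers for the next. The idea of taking least minimizers between barriers, and then showing that they avoid the barriers, is borrowed from Caffarelli and de la Llave \cite{CL}. We also use Kneser's counting argument, exchange arguments in the style of Jaco and Rubinstein \cite{JR}, and Gabai's sutured manifolds \cite{Ga}. The passage to contact structures rests on Eliashberg and Thurston \cite{ET}. Its effect on boundary slopes is studied in general by Massoni and Zung \cite{MZ}.

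In \S2 we set up the action and the normal surfaces. In \S3 we show that minimizers are nested, and in \S4 that they avoid the barriers. We prove Theorem \ref{foliation} in \S5, and Theorem \ref{main} and its corollaries in \S6.

\section{Preliminary constructions}

Let $K$ be a fibered knot of genus $g\ge1$, with exterior $M$, fiber $F$ and monodromy $\phi$. Put $G=\pi_1(M)$ and $\nu=\mu^{2g-1}\lambda$.

\begin{lemma}\label{action}
There is an action of $G$ on $\R$ by increasing homeomorphisms commuting with integer translations, such that:
\begin{itemize}
\item[(a)] point stabilizers are virtually abelian;
\item[(b)] $\mu$, $\lambda$ and $\mu\nu$ have no fixed points, while $\nu$ moves some points up and others down;
\item[(c)] the group of an incompressible torus in $M$ has no global fixed point.
\end{itemize}
\end{lemma}

\begin{proof}
Give the interior of $F$ a hyperbolic metric of finite area. The lifts of powers of $\phi$ define an action of $G$ on the circle at infinity. A point stabilizer meets $\pi_1(F)$ in a cyclic group, with cyclic quotient, which gives (a). Since $H^2(G;\Z)=0$, the action lifts to $\R$.

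If $F'\subset F$ is a subsurface of positive genus with connected boundary, then $\partial F'$ has translation number $\pm\chi(F')\neq0$; this is the Fuchsian case of the Milnor--Wood inequality \cite{Go}. An incompressible torus bounds a nontrivial knot exterior fibered by such subsurfaces, which gives (c).

The peripheral group fixes a cusp, so $\mu$ has integer translation number. Changing the lift by a homomorphism $G\to\Z$, we make this number $\pm1$, with the sign for which $\nu$ has translation number $0$. Finally, blow up each point in the orbit of the cusp to an interval. Let the peripheral group act on its interval through a homomorphism to $\Z$, with $\nu$ moving points in both directions. This gives (b) and preserves (a) and (c).
\end{proof}

Triangulate $F$ with one vertex, lying on $\partial F$. Join this triangulation to its image under $\phi$ by a sequence of flips, and place the resulting triangulations on successive fibers. The edges common to two consecutive triangulations cut $F$ into triangles and a quadrilateral. The products of these with an interval are the $3$-cells of a cell structure on $M$. We cut each vertical rectangle along a diagonal, so all faces are triangles. All vertices and vertical edges lie on $\partial M$, and the vertical edges form a meridian.

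Lift this structure to the universal cover $\tM=\widetilde F\times\R$, and call the triangulated surfaces $\widetilde F\times\{j\}$ \emph{layers}. By Lemma \ref{action}(b) we can assign real heights $h$ to the vertices equivariantly, so that they are strictly monotone along lifts of the meridian and of $\partial F$. We take each diagonal in $\partial\tM$ to join the lowest corner of its rectangle to the highest. Then $h$ extends to each boundary plane with lines as level sets. For a cell $\sigma$, let $h(\sigma)$ be the least height of its vertices. Since the action commutes with integer translations, some integer $k$ bounds the differences of heights within every cell.

A \emph{block} is a ball $\Omega=\bigcup_{|j|\le n}F_j\times[j,j+1]$ made of cells, where the $F_j\subset\widetilde F$ are compact discs increasing with $j$. Blocks exhaust $\tM$.

A \emph{region} is a codimension zero submanifold $U$ whose frontier $\Fr U$ is a properly embedded surface transverse to the cells. Its \emph{intervals} and \emph{pieces} are the components of its intersections with edges and faces. We call $U$ \emph{normal} if $\Fr U$ meets faces in arcs joining distinct edges, meets $3$-cells in discs crossing each edge at most once, and meets each edge of $\partial\tM$ at most once. We consider normal regions up to isotopy preserving the cells. Such a region is determined by its vertices and the number of frontier points on each edge.

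\begin{lemma}\label{layers}
Let $P$ be a nonempty subsurface of a normal frontier, disjoint from $\partial\tM$.
\begin{itemize}
\item[(a)] If $P$ is a component, it meets every layer in a noncompact set. Likewise, no finite nonempty system of normal arcs missing $\partial\tM$ continues from each of its endpoints into every adjacent face.
\item[(b)] If $P$ is compact and $\partial P$ lies in a block $\Omega$, then $P\subset\Omega$.
\item[(c)] If $P$ is a finite union of normal discs, their number is bounded in terms of the number of arcs in $\partial P$.
\end{itemize}
\end{lemma}

\begin{proof}
A normal curve in a layer follows a path without backtracking in the dual tree. So it never closes up, and never returns to a disc of triangles that it has left. A normal curve in a vertical rectangle that misses the vertical edges runs from bottom to top. So a normal disc missing $\partial\tM$ meets both the top and the bottom of its cell. This proves (a).

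A cell outside $\Omega$ has its top or its bottom outside $\Omega$. A disc of $P$ in such a cell would therefore lie on an infinite curve in $P$, which proves (b). In (c), every layer meeting $P$ meets $\partial P$. Moving upward one layer at a time, we see that each disc of $P$ is at bounded distance from $\partial P$.
\end{proof}

An interval is \emph{inner} if it contains no vertex. A \emph{strip} is a piece bounded by two inner intervals and two parallel arcs. A \emph{sheet} is a maximal set of inner intervals connected through strips. We call $U$ \emph{$r$-tame} if all sheets of $U$ and of its complement have at most $r$ intervals. By Lemma \ref{layers}(a), every finite sheet has an \emph{end}: an interval together with an adjacent face in which the arcs from its endpoints go to different edges.

Write $U\preceq U'$ if the regions can be positioned with $U$ in the interior of $U'$. An edge $e$ \emph{changes} under such a nesting if $U\cap e\subset U'\cap e$ adds a vertex or is not a bijection on intervals.

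\begin{lemma}\label{kneser}
For $r$-tame normal regions the following hold.
\begin{itemize}
\item[(a)] If $U\preceq U'$, the nesting is unique up to isotopy preserving the cells.
\item[(b)] There is $N(r)$ such that each edge has at most $N(r)$ intervals, and changes at most $N(r)$ times along any chain $U_1\preceq U_2\preceq\cdots$.
\end{itemize}
In particular, $\preceq$ is a partial order on these regions.
\end{lemma}

\begin{proof}
If two nestings differ, some inner interval of $U$ lies on one side of a point $y\in\Fr U'$ in the first nesting and on the other side in the second. In each adjacent face, disjointness forces the arcs from both of its endpoints to be parallel to the arc from $y$. The same situation then holds on the next edge. So the sheet has no end, a contradiction.

For (b) it suffices to bound the number of pairs $(i,J)$, where $J\subset e$ is an inner interval of $U_{i+1}$ disjoint from $U_i$; we allow $U_0=\emptyset$. The whole sheet of $J$ is disjoint from $U_i$. A path of at most $r$ faces leads from $J$ to an end $(J',f)$. If $J''$ is an interval on the edge of $J'$, belongs to the same or a later region, and is disjoint from $J'$, then one of the two arcs from $J'$ forces both arcs from $J''$ to the same edge of $f$. So the path of faces and edges determines $(i,J)$, and there are boundedly many paths. Antisymmetry follows by applying (b) to an alternating chain.
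\end{proof}

\section{Nesting of minimizers}

Knot groups are left-orderable, and $G$ acts freely on the edges of $\tM$. Fix a $G$-invariant total order on the edges, and order the free abelian group $\mathcal E$ on them by leading coefficient. Order $\R\oplus\mathcal E$ lexicographically. For a compact surface $P$ and $a>0$, let $|P|$ be the number of its points on edges, its \emph{weight}, and put
\[
\omega(P)=\Big(|P|,\ -\sum_e\#(P\cap e)\,e\Big),\qquad E_a(P)=\omega(P)-(a\chi(P),0).
\]
Let $e_a(P)=|P|-a\chi(P)$ be the real part. The second coordinate serves to break ties. A disc $\Delta$ has $E_a(\Delta)<0$ exactly when $|\Delta|\le a$, and we then call it \emph{light}.

A \emph{competitor} for a region $U$ agrees with $U$ outside a compact subset of the interior of $\tM$, and its frontier has no closed components. Differences of $E_a$ between the frontiers make sense, and $U$ is a \emph{minimizer} if no competitor has smaller $E_a$. We define minimizers in a block $\Omega$ in the same way, keeping the trace on $\partial\Omega$ fixed. We also allow two normal \emph{barriers}, between which all competitors must lie. Closed components can always be deleted from a frontier: by Lemma \ref{layers}(a), what they enclose contains no frontier of a barrier. We will use four elementary facts.

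\smallskip
(M1) An arc returning to its edge, or a disc in a $3$-cell crossing an edge twice, gives an isotopy lowering the weight, unless that edge is in $\partial\Omega$. Circles in faces and non-disc components in $3$-cells are removed, without raising $E_a$, by surgery on discs of weight zero and deletion of closed components. These moves avoid the barriers. So minimizers may be taken normal away from $\Fr\Omega$. Competitors with equal $E_a$ have the same number of points on every edge.

\smallskip
(M2) Let $\Delta$ be a light disc that misses the frontiers of the barriers and meets the frontier $S$ of a minimizer only in $\partial\Delta$. Then $\partial\Delta$ bounds a disc $\Delta_1\subset S$ with $\omega(\Delta_1)\le\omega(\Delta)$. Indeed, surgery on $\Delta$ lowers $E_a$, so it must create a closed component $\Delta\cup P$. Deleting this component shows $E_a(P)\le E_a(\Delta)<0$.

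\smallskip
(M3) A normal minimizer is $a$-tame, provided its barriers, if any, are. Indeed, take $n>a$ intervals joined by a tree of strips. Drilling these out changes $e_a$ by $2a-2n<0$. This is allowed unless the sheet contains a sheet of a barrier, which would be at least as large.

\smallskip
(M4) By Lemma \ref{layers}(b), changing a normal region inside a block creates closed components only inside that block. Hence a normal region is a minimizer if and only if it is one in every block. The property passes to limits in which the pattern in each cell, with the barriers, is eventually constant.

\begin{definition}
An \emph{$a$-family} consists of normal minimizers $U_c$ of $E_a$, without barriers, one for each $c\in\R$, such that:
\begin{itemize}
\item[1.] $U_c$ contains exactly the vertices with $h\le c$;
\item[2.] $\gamma U_c=U_{\gamma c}$ for $\gamma\in G$, and $U_c\preceq U_{c'}$ for $c\le c'$;
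\item[3.] for some $t$, each $U_c$ contains the $3$-cells with $c-h(\sigma)\ge t$ and misses those with $c-h(\sigma)\le -t$.
\end{itemize}
\end{definition}

Now fix a $b$-family $\{O_c\}$ and a number $a$ such that
\begin{equation}\label{stepsize}
b<a<2b,\qquad (b,a)\cap\Z=\emptyset .
\end{equation}
Let $\mathbf c=(c_1,c_2,c_3)$ with $c_1<c_2<c_3$. A \emph{solution} of $\mathbf c$ is a normal minimizer of $E_a$ between the barriers $O_{c_1}$ and $O_{c_3}$, agreeing with $O_{c_2}$ on $\partial\tM$. A \emph{solution in $\Omega$} is a minimizer in $\Omega$ between these barriers, whose trace on $\partial\Omega$ is the union of $O_{c_1}\cap\partial\Omega$ and a thin neighborhood of $O_{c_2}\cap\partial\tM\cap\partial\Omega$. Solutions in $\Omega$ exist, because $\chi$ is bounded above and only finitely many values of $E_a$ lie below any bound.

\begin{proposition}\label{nesting}
Suppose $\mathbf c\le\mathbf c'$ in each coordinate, and $c_1=c_1'$ or $c_3=c_3'$. Let $V$ be a solution of $\mathbf c$ in $\Omega$, and $V'$ a solution of $\mathbf c'$. Then $V\preceq V'$ on the faces of $\Omega$ that miss $\Fr\Omega$.
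\end{proposition}

\begin{proof}
We want to replace the two regions by their intersection and union. The difficulty is that this may create spheres, whose deletion could raise $E_a$.

If $c_3=c_3'$, put $X=V$, $Y=V'$ and $A=O_{c_1'}$. Otherwise let $X$, $Y$ and $A$ be the closures of the complements of $V'$, $V$ and $O_{c_3}$. In both cases $X\subset Y$ on $\partial\Omega$, and $X$ and $Y$ have the same upper barrier. The lower barrier of $Y$ is $A$, which lies between the barriers of $X$ and minimizes $E_b$. Let $S$, $S'$ and $S_A$ be the frontiers of $X$, $Y$ and $A$.

Call a piece a \emph{fold} if it meets exactly one edge and contains no vertex. We note:
\begin{itemize}
\item[(F)] A competitor for $X$ with the same $e_a$ as $X$ has no fold. Nor does the complement of a competitor for $Y$ with the same $e_a$ as $Y$.
\end{itemize}
For $V'$ this follows from (M1). For $V$ it follows from (M1) except at edges of $\partial\Omega$. There an inner interval belongs to $O_{c_1}$, so its piece reaches a second edge.

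Replace $X$ and $Y$ by competitors in $\Omega$ with the same $E_a$. Choose these to minimize first the number of points of $S\cap(S'\cup S_A)$ in faces of $\Omega$, then the number of circles in faces, and then the number of closed curves of this intersection. By innermost disc arguments, the faces contain no circles or bigons. So an arc of $S$ crosses an arc of $S'\cup S_A$ at most once.

An \emph{intersection disc} is a disc in $S$, $S'$ or $S_A$ bounded by a closed curve of $S\cap(S'\cup S_A)$ in $\Omega$. It lies in $\Omega$ by Lemma \ref{layers}(b). Call it \emph{usable} if it is innermost and is not a disc of $S$ with boundary on $S_A$. Every intersection disc in $S'\cup S_A$ contains a usable one. To a light usable disc $\Delta$ we can apply (M2), for $Y$ if $\Delta\subset S$ and for $X$ otherwise. If equality held, swapping the two discs would simplify the intersection. Thus the disc $\Delta_1$ given by (M2) satisfies
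\begin{equation}\label{strict}
\omega(\Delta_1)<\omega(\Delta).
\end{equation}

\step1 \emph{Every intersection disc has weight at least $a$.} Otherwise take one with least $\omega$, and take it innermost. By \eqref{strict} it is not usable, so it lies in $S$ and has boundary on $S_A$. By \eqref{stepsize} its weight is at most $b$. Now (M2) for $A$ gives a disc in $S_A$ with no larger $\omega$. This contains a usable disc with least $\omega$, contrary to \eqref{strict}.

\step2 \emph{No usable disc is light.} Otherwise let $\Delta$ be a usable disc with least $\omega$, so $|\Delta|=a$. By \eqref{strict}, $\Delta_1$ contains no usable disc. Hence $\Delta_1\subset S$, and $\Delta_1$ meets $S_A$. By Step 1 the curves of $\Delta_1\cap S_A$ are concentric, and the innermost one bounds a disc $\Delta_0$ carrying all the weight of $\Delta_1$.

Let $Z$ be the ball bounded by $\Delta\cup\Delta_1$; if $\Delta\subset S_A$, enlarge $Z$ slightly across $\Delta$. Put $P=S_A\cap Z$. Let $P'$ be whichever of $\partial Z\cap A$ and $\overline{\partial Z\setminus A}$ lies in $S$. It consists of annuli of weight zero and possibly $\Delta_0$. Replacing $P$ by $P'$ modifies $A$. Any sphere this creates contains two intersection discs, so it has weight at least $2a>2b$ and positive $E_b$. Therefore $E_b(P)\le E_b(P')$.

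Each component of $P$ has $E_b\ge0$. A disc component contains a usable disc, so its $E_b$ exceeds $E_b(\Delta_0)>0$. Any other component with odd $\chi$ has $e_b\ge b>a-b=e_b(\Delta_0)$. If $\Delta_0\subset P'$, then $P$ has an odd number of boundary curves. It then has a component with odd $\chi$, and $E_b(P)>E_b(P')$, which is false.

So $E_b(P')=0$, and $P$ too consists of annuli of weight zero. The modified region is then a minimizer with the same points on edges as $A$, and by (M1) its arcs join the same pairs of points. The curves $\partial P$ cross faces, by Lemma \ref{layers}(a). After pushing $P'$ off $S$, we have thus reduced the number of crossings with $S$. This is impossible, because there were no bigons.

\step3 \emph{The exchange.} Let $W=X\cap Y$ and $W'=X\cup Y$, with corners rounded. This preserves the total $E_a$. After deletion of closed components they are competitors for $X$ and $Y$. A sphere in their frontiers is made of patches of $S$ and $S'$, at least two of which are discs. By Step 1 it has $e_a\ge0$. Minimality now shows that the two competitors have the same $e_a$ as $X$ and $Y$, and that every closed component has $e_a=0$.

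If there is no sphere, the same argument applies to $E_a$. The two nested competitors then have the same number of points on every edge as $X$ and $Y$, and the proposition follows from (M1).

So suppose there is a sphere. Every sphere has weight $2a$, so it consists of two discs of weight $a$ and some annuli of weight zero. By Step 2 the discs lie in $S$ and meet $S_A$, so they lie inside $Y$. Hence the sphere is part of $\Fr W$. It bounds a component of $W$, since $S$ and $S'$ have no closed components. Call these components \emph{special balls}. Their patches in $S'$ have weight zero. All other closed components are tori of weight zero.

\step4 \emph{Wedges.} A \emph{wedge} is a triangle in a face bounded by subarcs $s\subset S$ and $t\subset S'$, meeting at the \emph{apex}, and a \emph{base} in the interior of an edge. It is \emph{inner} if it lies in $W$ near the apex, and \emph{outer} if it lies outside $W'$ there. We claim that there are no outer wedges.

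Otherwise take a smallest wedge that is either outer, or inner with apex not on a special ball. Let $R$ be the piece at its apex, of $W$ or of the complement of $W'$. By (F), $R$ does not reach the base. So its boundary, followed from the apex along $s$, turns onto an arc $t'\subset S'$ and then onto an arc $s'\subset S$. Since arcs cross at most once, $t'$ and $s'$ continue from their crossing to the base, on the side opposite to $R$. They bound a smaller wedge of the opposite kind. Hence the first wedge is outer, and the second has its apex on a special ball.

The patches of that ball in $S'$ meet no edges. So $t'$ leaves $X$ through another arc $s''\subset S$ before reaching the base. On the side of $t'$ away from $R$, the arc $s''$ ends on the base. On the other side it either ends on the base or crosses $t$. Accordingly $s''$ bounds a smaller outer wedge with $t'$ or with $t$. This proves the claim.

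\step5 \emph{There is no special ball.} Let $Z$ be one, and put $X_1=\overline{X\setminus Z}$. Every patch of $\partial Z$ has $e_a=0$, so $X_1$ has the same $e_a$ as $X$. By Step 1 the closed components of $\Fr X_1$ have $e_a\ge0$, so (F) applies after they are deleted.

Let $D$ be the set of edge points of $S$ that lie on $\partial Z$ or on these closed components. They lie on edges interior to $\Omega$. By Lemma \ref{layers}(a), some arc $s\subset S$ runs from a point of $D$ to a point $q\notin D$. It must meet $Z$. Let $t\subset S'$ be the arc through which it last leaves $Z$. The segment of $t$ in $Z$ starting there ends on another arc $s'\subset S$. Let $q'$ be the endpoint of $s'$ on the same side of $t$ as $q$. On that side, the boundary of the face passes in order through $p,q,q',p'$, where $p,p'$ are the endpoints of $t$.

There is a vertex between $q$ and $q'$, since otherwise $X_1$ has a fold at $q$. There are also vertices between $p$ and $q$, and between $q'$ and $p'$, since otherwise there is an outer wedge. So all three vertices lie on one side of $t$. Then $t$ returns to the edge containing the initial point of $s$, which is interior to $\Omega$. This contradicts (M1) for $Y$.
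\end{proof}

\section{Minimizers that avoid the barriers}

\begin{proposition}\label{families}
There are $a$-families for arbitrarily large $a$.
\end{proposition}

\begin{proof}
Let $O_c$ be the normal region containing the vertices with $h\le c$, whose frontier crosses each edge at most once. These regions satisfy conditions 1--3. By (M1) we need only compare $O_c$ with normal competitors. A competitor with $n$ extra points on edges differs from $O_c$ only in the cells adjacent to those points, so its $\chi$ differs by at most a constant times $n$. Hence $\{O_c\}$ is a $b$-family for small $b$. It now suffices to pass from any $b$-family $\{O_c\}$ to an $a$-family under the assumption \eqref{stepsize}.

\step1 \emph{Least solutions.} Take solutions of $\mathbf c$ in blocks exhausting $\tM$. The local arguments of (M3) and Lemma \ref{kneser} bound the number of their points on each edge far from the frontier of the block. So a subsequence converges to a solution $U(\mathbf c)$. By Proposition \ref{nesting}, $U(\mathbf c)$ precedes every solution of $\mathbf c$. By Lemma \ref{kneser} this property determines it, so $\gamma U(\mathbf c)=U(\gamma\mathbf c)$. Applying the proposition twice, through $(c_1,c_2,c_3')$, gives $U(\mathbf c)\preceq U(\mathbf c')$ whenever $\mathbf c\le\mathbf c'$.

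For a large integer $C$, put $U_c=U(c-C,c,c+C)$. These regions are $a$-tame and satisfy conditions 1--3. We will show that the constant in condition 3 does not depend on $C$.

\step2 \emph{Clusters.} By Lemma \ref{kneser}, each edge changes at most $N(a)$ times as $c$ increases. So there are one-sided limits $U_{c-}\preceq U_{c+}$, and they are minimizers between the corresponding limits of the barriers. Call an edge \emph{active at $c$} if it changes under this nesting. Link two such edges if they lie in a common $3$-cell, and call the connected components \emph{clusters}.

The number of orbits of pairs $(e,c)$ with $e$ active at $c$ is bounded independently of $C$. The integer part of $c-h(e)$ is constant on each orbit. We can therefore choose an integer $t>5k$, bounded independently of $C$, such that $c-h(e)$ is never within $3k$ of $t$ for such a pair. Each cluster then has $c-h(e)>t$ for all of its edges or for none. Call it \emph{high} in the first case.

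The patterns $\Fr U_{h(\sigma)+t}\cap\sigma$ in the $3$-cells $\sigma$ match along faces, are $G$-invariant, and miss $\partial\tM$. They define a closed normal surface $\Sigma\subset M$. Write $e_a$ as a sum of contributions from $3$-cells, by sharing each point and arc equally among the adjacent cells. For a cluster $\Gamma$ at $c$, let $\delta(\Gamma)$ be the change of these contributions from $U_{c-}$ to $U_{c+}$, summed over the cells containing an edge of $\Gamma$, modulo the stabilizer of $\Gamma$. Each cell is eventually inside $U_c$, so
\begin{equation}\label{count}
\sum_{\Gamma\ \mathrm{high}}\delta(\Gamma)=-e_a(\Sigma),
\end{equation}
where the sum is over orbits of clusters.

\step3 \emph{The surface $\Sigma$ is empty.} Let $\Gamma$ be a high cluster at $c$. For large $C$ its cells lie inside the upper barrier. If $\Gamma$ is finite, replacing $U_{c-}$ by $U_{c+}$ in these cells gives a competitor, so $\delta(\Gamma)\ge0$.

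If $\Gamma$ is infinite, its stabilizer acts cocompactly on it, and is amenable by Lemma \ref{action}(a). Add to $U_{c-}$ the part of $U_{c+}$ lying in a F\o lner set of $n$ fundamental domains. The cut along the boundary of this set has complexity $o(n)$. Every closed component that is created meets the cut, so there are $o(n)$ of them. Thus $n\,\delta(\Gamma)+o(n)\ge0$, and again $\delta(\Gamma)\ge0$.

By \eqref{count}, $|\Sigma|\le a\chi(\Sigma)$. By Lemma \ref{layers}(a), $\Sigma$ has no spheres. Hence $\Sigma$ is empty, and $U_c$ contains every $3$-cell with $c-h(\sigma)\ge t$. The same argument for the complements, starting from $U_{c+}$, gives the other half of condition 3.

Finally, let $C\to\infty$ along an ultrafilter. The limit satisfies conditions 1--3. For each $c$ the frontiers of the barriers leave every block, so by (M4) the limit is an $a$-family.
\end{proof}

\section{Taut foliations with boundary slope $2g-1$}

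We now prove Theorem \ref{foliation}.

\begin{proof}
Take an $a$-family $\{U_c\}$, with $a$ to be chosen large.

\step1 \emph{A lamination.} Replace each level $c$ at which some edge changes by the two levels $c\pm$. By Lemma \ref{kneser}, the points of all the frontiers on an edge are canonically ordered, and form finitely many compact monotone families. Embed them in the edge, equivariantly, and join them by disjoint arcs and discs. We obtain a cooriented lamination $\Lambda$ of $M$, whose lifted leaves are the components of the frontiers.

Each lifted complementary region lies between $\Fr U_{c-}$ and $\Fr U_{c+}$ for a single $c$. So the fundamental group of any leaf or complementary region fixes a point of $\R$. On $\partial M$, the lamination is the foliation by level sets of $h$, with some leaves opened up to product bands.

\step2 \emph{Complementary regions.} A $3$-cell has finitely many types of normal disc. So all but boundedly many components of its complement in $\Lambda$ lie between parallel discs. Hence the completed complement of $\Lambda$ is the union of a compact part of bounded complexity and an $I$-bundle, attached along vertical annuli and rectangles of bounded total length. These bounds depend only on the cell structure.

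Add to the compact part those components of the $I$-bundle that miss $\partial M$ and have compact lifts to $\tM$. They have bounded size by Lemma \ref{layers}(c). They include all components whose two sides have opposite coorientations, since these are made of sheets. The remaining components are therefore products. So each component $N$ of the enlarged compact part is a sutured manifold, with $R_\pm$ lifting into $\Fr U_{c\pm}$ and with the vertical boundary as sutures. The possibilities for $N$, together with the arcs of edges inside it, form a finite list independent of $a$.

\step3 \emph{For large $a$, every $N$ is taut.} A sphere in $N$ bounds a ball in $M$. This ball contains no leaf, by Lemma \ref{layers}(a), and hence none of the remaining $I$-bundle. So $N$ is irreducible.

Suppose a surface $T\subset N$ without spheres spans the sutures, separates $R_-$ from $R_+$, and has $\chi(T)>\chi(R_-)$. Fix such a $T$, with $\partial T=\partial R_-$, for each member of the list that has one. Take $a$ larger than all their weights. Then $e_a(T)<e_a(R_-)$.

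In a lift of $N$, add to $U_{c-}$ the part between $R_-$ and $T$. If the lift is compact, no sphere is created, because each adjacent component of the $I$-bundle is noncompact or meets $\partial\tM$. This contradicts minimality. If the lift is noncompact, its stabilizer is amenable, and the F\o lner argument of \S4 gives the same contradiction. We treat $R_+$ in the same way.

So no such $T$ exists, and in particular $R_\pm$ are incompressible. If a suture bounds a disc, then $N=D^2\times I$. Otherwise, any surface that spans the sutures and is homologous to $R_\pm$ has no disc components, and some union of its components separates $R_-$ from $R_+$. Hence $R_\pm$ minimize the Thurston norm, and $N$ is taut.

\step4 \emph{Filling in.} Attach the remaining compact components of the $I$-bundle. This is a gluing along product annuli and discs, and no disc is glued along its whole boundary, so the result is still taut \cite[\S3]{Ga}. By Gabai's theorem \cite[Theorems 4.2 and 5.5]{Ga}, it has a taut foliation tangent to $R_\pm$ and transverse to the sutures, with no Reeb annuli on the sutures.

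This foliation extends over each noncompact component of the $I$-bundle, transversely to the fibers. Indeed, finitely many boundary circles of a connected noncompact surface represent part of a free basis of its fundamental group, so their holonomy can be prescribed. We obtain a cooriented foliation $\mathcal F\supset\Lambda$. By Step 1 and Lemma \ref{action}(b), its boundary foliation has the stated properties.

\step5 \emph{Tautness.} Noncompact leaves meet closed transversals, and so do leaves meeting $\partial M$. Suppose $Q$ is a closed leaf. It bounds a submanifold $X$ in the interior of $M$, and a vector field transverse to $\mathcal F$ shows that $Q$ is a torus. Its group fixes a point of $\R$, so $Q$ is compressible by Lemma \ref{action}(c). Thus $X$ is a solid torus or lies in a ball, and $\pi_1(X)$ has cyclic image in $G$.

A lift of $X$ therefore either meets only finitely many layers, or meets each layer in a compact set. By Lemma \ref{layers}(a), $X$ contains no leaf of $\Lambda$. But each leaf added in Step 4 meets a closed transversal or a transversal with both ends on $\Lambda$, and neither can enter $X$. So there are no closed leaves, and $\mathcal F$ is taut.
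\end{proof}

\section{Legendrian L-space knots}

Let $K$ be an L-space knot. Write $\mathcal S_n=SFH(-M,-\Gamma_n)$ for sutured Floer homology over $\Z/2$, where $\Gamma_n$ consists of two curves of slope $n$. Thus $\mathcal S_\infty=\widehat{HFK}(-S^3,K)$. We use the following known results.

\begin{itemize}
\item[(H1)] $K$ is fibered \cite{Ni}. For some $m$, the even and odd parts of $\mathcal S_\infty$ have dimensions $m+1$ and $m$. The $U$-torsion of $HFK^-(-S^3,K)$ lies in odd Maslov grading. Both facts are read from the staircase complex \cite{OS}.
\item[(H2)] For an integer $n\ge2g$, the dual knot in the $n$-surgery is Floer simple \cite{RR}. So $\mathcal S_n$ has dimension $n$ and lies in one $\Z/2$-grading.
\item[(H3)] A Legendrian representative $L$ of $K$ in any $(S^3,\xi)$ has a homogeneous invariant $\mathfrak L(L)\in HFK^-(-S^3,K)$, which is $U$-torsion if $\xi$ is overtwisted \cite{LOSS}. Attach to the complement of $L$ a basic slice ending at the meridian. For one of the orientations of $L$, the contact class of the result is the image $\widehat{\mathfrak L}(L)\in\mathcal S_\infty$ of $\mathfrak L(L)$ \cite{SV}.
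\item[(H4)] Attaching a contact layer induces a map that preserves contact classes and relative $\Z/2$-gradings. If a contact manifold has nonzero class, so does every submanifold with convex boundary \cite{HKM}. The map of a basic slice from $\infty$ to $n+1$ fits into Honda's bypass exact triangle $\mathcal S_\infty\to\mathcal S_{n+1}\to\mathcal S_n\to\mathcal S_\infty$ \cite{EVZ}.
\end{itemize}

We now prove Theorem \ref{main}.

\begin{proof}
We will perturb the foliation to a contact structure, and show that its contact class survives twisting past the meridian.

\step1 \emph{A pair of contact structures.} Choose coordinates $(s,\theta)\in(\R/\Z)^2$ on $\partial M$, with $s$-circles representing $(2g-1)\mu+\lambda$ and $\theta$-circles representing $-(2g\mu+\lambda)$. Graphs $\theta(s)$ of degrees $0,1,2$ then have slopes $2g-1$, $\infty$, $2g+1$. Attach an outer collar with coordinate $u$. On it, $\ker(d\theta-f_u(s,\theta)\,ds)$ is a positive contact structure if $\partial_uf>0$, and a negative one if $\partial_uf<0$.

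Isotope the foliation of Theorem \ref{foliation} so that near $\partial M$ it has the form $d\theta=f(s,\theta)\,ds$. Since its holonomy moves points in both directions, we can arrange $f<0$ along $\theta=0$. We may also assume that its leaves are smooth, that its tangent field is continuous, and that every point lies on a smooth closed transversal \cite{Ca,CKR}. Such a foliation is $C^0$-approximated by positive and negative contact structures $\xi_\pm$; apply \cite{ET,Bo,KR} to its double. For close approximations, every point of $M$ lies on a loop positively transverse to both. Their boundary foliations are $d\theta=f^\pm ds$, with $f^+<0$ along $\theta=0$.

Choose smooth functions $f^+<f_0<f_1<f_2$ such that $d\theta=f_j\,ds$ has exactly two closed leaves, both hyperbolic and of degree $j$. This is possible because at each stage some graph of degree $j$ is everywhere steeper than the preceding line field. We put the two closed leaves next to that graph.

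Let $\Sigma'$ be a surface of large genus with one boundary component. Glue $M'=\Sigma'\times S^1$ to the far end of the collar, with the $\theta$-circles as fibers, to form a closed manifold $M^+$. Fix an integer $\ell>\max(|f_2|,|f^-|)+1$. When the genus is large enough, $M'$ has foliations transverse to the fibers with boundary $d\theta=\pm\ell\,ds$ \cite{Wo}. Approximate the first by a positive contact structure and the second by a negative one. Join these to $\xi_\pm$ by monotone families $f_u$ on the collar, the increasing family passing through $f_0,f_1,f_2$.

We now have contact structures $\xi_\pm$ on $M^+$, both transverse to the fibers outside $M$. The collar contains successive convex tori $T_0,T_1,T_2$ for $\xi_+$, each with two dividing curves, of slopes $2g-1$, $\infty$ and $2g+1$.

\step2 \emph{Nonvanishing.} Every point of $M^+$ lies on a loop positively transverse to both $\xi_+$ and $\xi_-$. Hence some closed $2$-form is positive on both, and $\xi_+$ is weakly semi-fillable \cite{ET,Ma}. Cap off the other boundary component of the filling \cite{El}. The homology of $M'$ generates that of $M^+$, so Legendrian surgery on a link in $M'$ yields a weakly fillable rational homology sphere. This is strongly fillable \cite{OO}, and so has nonzero contact class \cite{Gh}. By (H4), the knot exterior bounded by $T_2$ has nonzero contact class.

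Fill the exterior bounded by $T_0$ with the standard neighborhood of a Legendrian knot. This gives a contact structure $\xi$ on $S^3$ and a Legendrian representative $L$ of $K$ with $tb(L)=2g-1$. By \cite{Ho}, the layer from $T_0$ to $T_2$ begins with a basic slice from $2g-1$ to $\infty$, followed by one from $\infty$ to $2g+1$. Let $\psi:\mathcal S_\infty\to\mathcal S_{2g+1}$ be the map of the second slice. By (H3) and (H4), for a suitable orientation of $L$,
\[
\psi\big(\widehat{\mathfrak L}(L)\big)\ne0 .
\]

\step3 \emph{Tightness.} The groups in the exact triangle containing $\psi$ have dimensions $2m+1$, $2g+1$ and $2g$. Hence
\[
\operatorname{rank}\psi=\tfrac12\big((2m+1)+(2g+1)-2g\big)=m+1 .
\]
By (H2), $\psi$ vanishes on the even part or on the odd part of $\mathcal S_\infty$. By (H1) and the rank, it vanishes on the odd part. So $\mathfrak L(L)$ is nonzero and has even grading. By (H1) it is not torsion, and by (H3) the contact structure $\xi$ is tight. It is therefore the standard one, so $\tbm(K)\ge2g-1$. The Bennequin inequality gives equality.
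\end{proof}

\begin{proof}[Proof of Corollaries \ref{width} and \ref{surgery}]
By the Bennequin inequality, a representative $L$ with $tb=2g-1$ has $r=0$. Its stabilizations realize every pair allowed by that inequality and by parity.

If $w(K)>2g-1$, there is a convex torus representing $K$ with a finite slope $p/q>2g-1$, where $p,q>0$. Its Legendrian divides are cables with $tb=pq$. They bound Seifert surfaces with $-\chi=pq-p+q(2g-1)<pq$, which is impossible. So $w(K)=2g-1$.

A surgery of slope less than $2g-1$ is a negative contact surgery on $L$. It is therefore a Legendrian surgery on a link \cite{DG}, and is Stein fillable.
\end{proof}

\end{document}
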